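\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{AppLemma}{Lemma}
\renewcommand{\theAppLemma}{A.\arabic{AppLemma}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{The Connectivity of the Moduli Space of Tropical Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space $\Delta_g$ of tropical curves of genus $g$ and volume one is
known to be simply connected and to have no reduced rational homology below
degree $2g-1$. We show that it is always 2-connected and that, for infinitely
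many $g$, it is not 3-connected. Its first non-zero homotopy group has degree
at most $6\sqrt g$ for all large $g$, at least $\log g/(\log\log g)^2$ for
almost all $g$, and at most $7\log g$ for a positive proportion of $g$. Every
prime occurs in the torsion of the homology of these spaces.
\end{abstract}

\maketitle

\noindent{\it 2020 MSC: 14T20, 20F65, 55M35, 57M07.}

\tableofcontents

\section{Introduction}

Much of the work \cite{ACP}, \cite{Chan}, \cite{CGP1}, \cite{CGP2} on the
topology of tropical moduli spaces comes from their relation to the moduli of
algebraic curves \cite{AbCP}, to Outer space \cite{CV}, and to Kontsevich's
graph complex \cite{Kon}, \cite{W}. In particular, M. Chan, S. Galatius and
S. Payne \cite{CGP1} used these spaces to find exponentially many cohomology
classes of $\mathcal M_g$ in degree $4g-6$.

Let $g\ge2$, and let $\Delta_g$ be the moduli space of stable tropical curves
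of genus $g$ whose edges have total length $1$. According to \cite{CGP1}, its
reduced rational homology is computed by the graph complex and vanishes in
degrees below $2g-1$. This vanishing is equivalent to a theorem of
T. Willwacher \cite{W}.

Far less is known over the integers. D. Allcock, D. Corey and S. Payne
\cite{ACP} proved that $\Delta_g$ is simply connected. They also showed that
$\Delta_3$ is homotopy equivalent to $S^5$ and that the homology of $\Delta_4$
has 2-torsion and 3-torsion. For genus two with marked points, 2-torsion was
found by M. Chan \cite{Chan}. These papers leave open how highly connected
$\Delta_g$ is, and even whether its connectivity tends to infinity with $g$.
To our knowledge, no torsion at a prime $p\ge5$ had been found.

Let us denote by $\kappa(g)$ the least $k$ with $\tH_k(\Delta_g;\Z)\neq0$, and
set $\kappa(g)=\infty$ if there is no such $k$. By the Hurewicz theorem, this
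is also the degree of the first non-zero homotopy group. The following simple
observation suggests that $\kappa(g)$ depends on the arithmetic of $g-1$.

\begin{Proposition}\label{digits}
If $\tH_k(\Delta_g;\Z)\ne0$, then there is a prime $p$ such that $g-1$ is a
sum of at most $2k+3$ integers of the form $\pm p^a$ with $1\le p^a\le3g$.
\end{Proposition}

\begin{proof}
The curves which have a loop or a vertex of positive weight form a
contractible subcomplex $\Delta^{lw}_g$ \cite[Theorem 1.1]{CGP2}. As in
\cite{ACP}, we filter $\Delta_g/\Delta_g^{lw}$ by the number of edges. The
successive quotients are wedges of the spaces $S_\Ga/\Aut(\Ga)$. Here $\Ga$ is
a connected loopless graph of genus $g$ with all valences at least $3$, and
$S_\Ga$ is the one-point compactification of the space $W_\Ga$ of real
functions with sum zero on the edges of $\Ga$.

Hence $\tH_k(S_\Ga/\Aut(\Ga);\Z_{(p)})\neq0$ for some $\Ga$ and some prime
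$p$. If $P$ is a Sylow $p$-subgroup of $\Aut(\Ga)$, the transfer shows that
\begin{equation}\label{sylow}
\tH_k(S_\Ga/P;\Z)\ne0\,.
\end{equation}
Suppose that $P$ has $r$ orbits of edges. Then $\dim W_\Ga^P=r-1$, so
$S_\Ga/P$ is an $(r-1)$-fold suspension and $r\le k+1$. Since $\Ga$ is
connected, there are at most $r+1$ orbits of vertices. Finally, $g-1$ is the
number of edges minus the number of vertices, and neither number exceeds
$3g$.
\end{proof}

We show that torsion does appear in very low degrees. Our main result is the
following theorem.

\begin{Theorem}\label{main}
~
\begin{enumerate}
\item The space $\Delta_g$ is 2-connected for every $g\ge2$.
\item For every prime $p\ge5$ there are infinitely many $g$ such that the
finite group $\pi_3(\Delta_g)$ maps onto $(\Z/p)^{p-1}$.
\item For all sufficiently large $g$ we have $\kappa(g)\le6\sqrt g$.
\item The inequality $\kappa(g)\ge\log g/(\log\log g)^2$ holds on a set of
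density one. The inequality $\kappa(g)\le7\log g$ holds on a set of positive
lower density.
\end{enumerate}
\end{Theorem}

Thus $\liminf\kappa(g)=3$, while $\limsup\kappa(g)=\infty$.

We obtain homology classes from cycles in the fixed point sets of finite
$p$-groups acting on Outer space. The tool is the classical separation of
isotropy groups from Smith theory \cite{tD}. Graphs with $p$-symmetry were
used in a related way by H. Glover, G. Mislin and S. Voon \cite{GMV} to compute
Farrell cohomology of $\Out(F_{p-1})$. The idea of producing cycles of graphs
from moduli spaces of ribbon graphs goes back to M. Kontsevich \cite{Kon}.

\subsection{Remarks on the remaining gap}
We do not determine $\kappa(g)$ exactly, and we do not know whether
$\kappa(g)=O(\log g)$ holds for all large $g$. Let us also point out that the
classes in Theorem \ref{main} cannot be seen in the graph complex, with any
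coefficients. In genus $g$ that complex has no generators with fewer than $g$
edges.

\medskip\noindent
{\bf Notation and conventions.} Homology has integer coefficients, and $C_*(X)$
is the reduced cellular chain complex of a pointed CW complex $X$. Graphs are
finite and connected, and the genus of a graph is its first Betti number. All
valences are at least $3$, except at the marked points of the spines in
Section \ref{planar}. We write $X^H$ for fixed points and $C_H$ for
coinvariants.

\subsection{Plan of the paper}
In Section \ref{cells} we prove that $\Delta_g$ is 2-connected. Section
\ref{review} collects the facts we need about Outer space and about an
auxiliary space $\tE$. In Section \ref{detect} we formulate Theorem
\ref{detection}, which turns cycles of fixed points into homology classes of
$\Delta_g$. Its proof takes up Section \ref{proof1}. We apply it to
edge-regular graphs in Section \ref{regular} and to cyclic covers of planar
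graphs in Section \ref{planar}. These two sections are independent of each
other. The proof of Theorem \ref{main} is completed in Section \ref{proof2},
with the help of two counting estimates from the Appendix.

\section{The homology of $\Delta_g$ in degrees at most two}\label{cells}

We first dispose of graphs with parallel edges (compare \cite{ACP}).

\begin{Lemma}\label{parallel}
If a loopless graph $\Ga$ has two parallel edges, then $S_\Ga/\Aut(\Ga)$ is
contractible.
\end{Lemma}

\begin{proof}
Let us number the edges in each parallel class. The quotient of $W_\Ga$ by
the permutations of parallel edges is the convex cone $D$ of functions which
are non-decreasing on each class. The group $\Aut(\Ga)$ acts on $D$ by
permuting the classes and preserving the numbering.

Let $v\in D$ take the value $i-(m+1)/2$ on the $i$-th edge of each class of
size $m$. This vector is invariant and non-zero, and $\langle x,v\rangle\ge0$
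for $x\in D$. Hence $|x+tv|\ge\max(|x|,t|v|)$ for $t\ge0$. Therefore
$x\mapsto x+tv$, $0\le t\le\infty$, is an equivariant contraction of the
one-point compactification of $D$.
\end{proof}

\begin{Proposition}\label{twoconn}
We have $\tH_k(\Delta_g)=0$ for $k\le2$.
\end{Proposition}

\begin{proof}
Suppose that $\tH_k(\Delta_g)\ne0$, and take $\Ga$, $P$ and $r$ as in the
proof of Proposition \ref{digits}. By Lemma \ref{parallel} the graph $\Ga$ is
simple. In particular, it has at least six edges and $P$ acts faithfully on
them. We deduce from (\ref{sylow}) that $k\ge3$.

If $P=1$, then $k=r-1\ge5$. Otherwise let $S$ be the unit sphere in the
orthogonal complement of $W_\Ga^P$. The space $S/P$ is non-empty and
connected. (If $S$ consists of two points, $P$ interchanges them.) Since
$S_\Ga/P$ is the $r$-fold suspension of $S/P$, we get $k\ge r+1$.

It remains to show that $S/P$ is simply connected when $r=1$. In this case
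$\dim S\ge4$. By Armstrong's theorem \cite{Arm}, which is used in the same way
in \cite{ACP}, the group $\pi_1(S/P)$ is the quotient of $P$ by the subgroup
generated by the elements having a fixed point in $S$. An element without
fixed points generates a cyclic $p$-group $Q$ which acts simply transitively
on the edges.

Such a group cannot exist. Indeed, the stabilizers in $Q$ of the ends $u,v$ of
an edge are nested, say $Q_u\subset Q_v$. Then $Q_u$ fixes the edge $uv$, so
$Q_u=1$. The half-edges form at most two $Q$-orbits, and each orbit contains
at most one half-edge at $u$. Hence $u$ has valence at most $2$, a
contradiction.
\end{proof}

\section{Review of Outer space and of the space $\tE$}\label{review}

\subsection{The pointed complex $Y$}
Let $G=\Out(F_g)$. Outer space \cite{CV} is a locally finite union of open
simplices, one for each equivalence class of graphs $\Ga$ with a marking
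$\pi_1(\Ga)\cong F_g$. The points of this simplex are the metrics of total
length $1$ on $\Ga$. The group $G$ acts by changing the marking, and the
stabilizer of the simplex is $\Aut(\Ga)$.

Let us add the missing faces, on which the edges of length zero contain a
cycle. We collapse these faces, together with the simplices of all graphs
having a loop, to a base point. The resulting pointed $G$-space $Y$ satisfies
\begin{equation}\label{quotient}
Y/G=\Delta_g/\Delta_g^{lw}\simeq\Delta_g\,.
\end{equation}
By the {\it cells} of $Y$ we mean those of the barycentric subdivision. The
stabilizer of a cell other than the base point is finite and fixes this cell
pointwise. In particular, $C_*(Y)_G$ computes $\tH_*(\Delta_g)$.

\begin{Lemma}\label{conn}
If $H\subset G$ is a finite subgroup, then $\pi_{j-1}(Y^H)=0$ for
$1\le j<(g+1)/|H|$.
\end{Lemma}

\begin{proof}
The space $Y^H$ is built from the base point by attaching one simplex for
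each $H$-invariant marked loopless graph. The vertices of this simplex are the
$H$-orbits of edges. A loopless graph has at least $g+1$ edges, so the simplex
has dimension at least $(g+1)/|H|-1$.
\end{proof}

We call a cell of $Y^P$, other than the base point, {\it maximal} if it is not
a face of another cell of $Y^P$.

\begin{Lemma}\label{rigid}
Let $p\ge5$ be a prime, $\sigma$ the open simplex of a marked loopless graph
$\Ga$, and $P\subset\Aut(\Ga)$ a $p$-group. Suppose that each vertex of $\Ga$
either is trivalent or has $p$ half-edges which are permuted transitively by
its stabilizer in $P$. Then the top-dimensional cells of $\sigma^P$ are
maximal in $Y^P$.
\end{Lemma}

\begin{proof}
Otherwise some vertex can be expanded to a tree which has an internal edge and
is invariant under the stabilizer of this vertex. The vertex must have valence
$p$, so the tree has $p$ leaves and at most $p-3$ internal edges. An
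automorphism of order $p$ then fixes each internal edge together with its
ends. Hence it cannot permute the leaves transitively.
\end{proof}

\subsection{The space $\tE$}
Let $P\ne1$ be a finite $p$-group. Let $E$ be the join of countably many
copies of the set $\bigsqcup_H P/H$, where $H$ runs over the proper subgroups
of $P$. Then $E^P$ is empty and $E^H$ is contractible for every proper $H$.
These two properties determine a $P$-CW complex up to equivariant homotopy
equivalence \cite[Section I.6]{tD}.

Let $\tE$ be the unreduced suspension of $E$, based at one of its poles. Then

--- $\tE^P=S^0$;

--- $\tE$ is $H$-equivariantly contractible for every proper subgroup $H$.

\noindent
We set
$$
T_j(P)=\tH_j(\tE/P)=\tH_{j-1}(E/P)\,.
$$
The automorphisms of $P$ act on $\tE$, and hence on $T_j(P)$. Inner
automorphisms act trivially on $T_j(P)$.

\begin{Lemma}\label{T}
~
\begin{enumerate}
\item For $s\ge1$ we have $T_{2s}(\Z/p)=\Z/p$, and $\la\in\F_p^\times$ acts on
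this group as $\la^s$.
\item If the Frattini quotient of $P$ is $Q=(\Z/p)^2$, then
$T_3(P)\cong(\Z/p)^{p-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the first case $E/P$ is a classifying space of $\Z/p$, and the statement is
the standard description of $H_{2s-1}(\Z/p)$.

In the second case a subgroup of $P$ is proper if and only if its image in $Q$
is proper. So we may assume that $P=Q$. The non-free part of $E$ is the
disjoint union of the contractible spaces $E^L$, where $L$ runs over the $p+1$
subgroups of order $p$, and $Q/L$ acts freely on $E^L$. Comparing homotopy
orbits with orbits, we get a homotopy pushout square
$$
\begin{CD}
\bigsqcup_L BQ @>>> BQ\\
@VVV @VVV\\
\bigsqcup_L B(Q/L) @>>> E/Q\,.
\end{CD}
$$
The upper map is onto on $H_2$, and $H_2(Q/L)=0$. By the Mayer--Vietoris
sequence, $H_2(E/Q)$ is the kernel of $\bigoplus_LQ\to Q\oplus\bigoplus_LQ/L$.
This is the kernel of the surjection $\bigoplus_LL\to Q$, which has rank
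$p-1$.
\end{proof}

\section{From cycles of fixed points to homology classes}\label{detect}

Let us fix the following data:

--- a finite $p$-subgroup $P\ne1$ of $G$, with normalizer $N$;

--- a torsion-free subgroup $\La\subset G$ which commutes with $P$;

--- a cycle $z\in C_d(Y^P)_\La$;

--- an oriented maximal cell $\tau$ of $Y^P$ of dimension $d$.

The group $\La$ acts freely away from the base point. So, for an oriented cell
$\tau'$ of $Y^P$, the orbit $\La\tau'$ has a well defined coefficient
$z(\tau')\in\Z$ in $z$. An element $\ga\in N$ acts on $P$ by conjugation, and
we denote by $\ga_*$ the induced automorphism of $T_*(P)$. Consider the finite
sum
\begin{equation}\label{Theta}
\Theta=\sum_{\ga\in P\backslash N/\La}z(\ga^{-1}\tau)\,\ga_*\,.
\end{equation}

\begin{Theorem}\label{detection}
If $k<p(g+1)/|P|$, then there is a homomorphism
$$
\Phi:\tH_k(\Delta_g)\to T_{k-d}(P)
$$
whose image contains $\Theta(T_{k-d}(P))$.
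\end{Theorem}

All our non-vanishing results come from this theorem. Before proving it, let
us look at the simplest case.

\medskip\noindent
{\bf Example.} Let $p\ge5$ and let $\Ga$ be the wheel with $p$ spokes, so that
$g=p$. We take the group of rotations for $P$ and put $\La=1$. The invariant
metrics on $\Ga$ form a segment. Both its ends are at the base point, because
at one end the rim is contracted and at the other end the graph becomes a
rose. So this segment is a cycle $z$ of dimension $1$. By Lemma \ref{rigid}
either of its halves can serve as $\tau$.

The dihedral group $\Aut(\Ga)$ fixes the segment pointwise, and a reflection
acts on $P$ as $-1$. Hence $\Theta=1+(-1)^2=2$ on $T_4(P)$. We conclude that
{\it the finite group $H_5(\Delta_p)$ maps onto $\Z/p$}. Together with the
computation for $\Delta_4$ in \cite{ACP}, this already shows that every prime
occurs in the torsion.

\section{Proof of Theorem \ref{detection}}\label{proof1}

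We first define $\Phi$, then construct cycles, and finally evaluate $\Phi$ on
them. Let us write $B=S^d\wedge\tE$. For a proper subgroup $H\subset P$ both
$B^H$ and $B/H$ are contractible.

\subsection{The homomorphism $\Phi$}
The cells which do not have $\tau$ as a face form a $P$-invariant subcomplex
$Y_0\subset Y$. Here $\tau$ counts as a face of itself. The complex $Y/Y_0$ is
finite. Since $\tau$ is maximal, $(Y/Y_0)^P=S^d=B^P$. All the remaining cells
have proper stabilizers in $P$. Therefore this identification extends, orbit
by orbit, to a cellular $P$-map
$$
\phi:Y\to Y/Y_0\to B\,.
$$
The formula
\begin{equation}\label{Phi}
\Phi(c)=\sum_{\ga\in P\backslash G}\phi(\ga c)
\end{equation}
has finitely many non-zero terms and defines a chain map
$C_*(Y)_G\to C_*(B)_P$. By (\ref{quotient}) it induces a homomorphism
$\tH_k(\Delta_g)\to T_{k-d}(P)$.

\subsection{The cycles}
Let $K=P\times\La\subset G$. We let $\La$ act trivially on $\tE$ and define
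$X$ as the union of $Y^P=Y^P\wedge S^0$ and the $k$-skeleton of
$Y^P\wedge\tE$. The stabilizer in $K$ of a cell of $X$ outside $Y^P$ is a
proper subgroup $H$ of $P$. For such a subgroup $k<(g+1)/|H|$. Hence, by Lemma
\ref{conn}, the inclusion $Y^P\subset Y$ extends to a cellular $K$-map
$$
f:X\to Y\,.
$$
For every cycle $e\in C_{k-d}(\tE)_P$ we get a cycle $z\otimes e\in C_k(X)_K$,
and hence a cycle $f(z\otimes e)\in C_k(Y)_G$. It suffices to prove that
\begin{equation}\label{value}
\Phi[f(z\otimes e)]=\Theta[e]\,.
\end{equation}

\subsection{The evaluation}
Let us group the terms of (\ref{Phi}) according to double cosets. On
$C_*(X)_K$ we obtain $\Phi f=\sum_{\ga\in P\backslash G/K}\Psi_\ga$, where
$$
\Psi_\ga(c)=\sum_{x\in K_\ga\backslash K}\phi(\ga xf(c))\,,\qquad
K_\ga=K\cap\ga^{-1}P\ga\,.
$$
Since $\La$ is torsion-free, the finite group $K_\ga$ is contained in $P$.

Suppose first that $\ga\notin N$. Then $H=\ga K_\ga\ga^{-1}$ is a proper
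subgroup of $P$. The formula for $\Psi_\ga$ defines a chain map to the acyclic
complex $C_*(B)_H$. Hence $\Psi_\ga$ is zero in homology.

Now let $\ga\in N$, so that $K_\ga=P$. Then $\Psi_\ga$ is obtained by taking
$P$-coinvariants from the chain map
$$
\Psi:C_*(X)_\La\to C_*(B)\,,\qquad \Psi(c)=\sum_{x\in\La}\phi(\ga xf(c))\,.
$$
Let $\alpha$ be the automorphism of $P$ given by conjugation by $\ga$. The map
$\Psi$ has two properties:

--- $\Psi(yc)=\alpha(y)\Psi(c)$ for $y\in P$;

--- a cell fixed by $H\subset P$ is sent to $C_*(B^{\alpha(H)})$.

\noindent
The restriction $\psi:C_*(Y^P)_\La\to C_*(S^d)$ of $\Psi$ takes the
coefficient of $\ga^{-1}\tau$. The chain map $\Psi'=\psi\otimes\alpha_*$ has
the same two properties and the same restriction.

We construct a homotopy $D$ between $\Psi$ and $\Psi'$ which also has these
two properties. Set $D=0$ on $C_*(Y^P)_\La$ and proceed by induction on the
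dimension. Choose a cell $c$ in each of the remaining $P$-orbits, and let $H$
be its stabilizer. Then $\Psi c-\Psi'c-D\partial c$ is a cycle in the acyclic
complex $C_*(B^{\alpha(H)})$. We choose $Dc$ in this complex with that cycle
as its boundary, and extend $D$ to the orbit by the first property.

The homotopy $D$ descends to $P$-coinvariants. Therefore
$$
[\Psi_\ga(z\otimes e)]=z(\ga^{-1}\tau)\,\ga_*[e]\,.
$$
Summing over $\ga$ we get (\ref{value}), and the theorem follows. \qed

\section{Edge-regular $p$-groups}\label{regular}

Fix a prime $p\ge5$ and let $F=\langle a\rangle*\langle b\rangle$ be the free
product of two cyclic groups of order $p$. Its abelianization is
$Q=(\Z/p)^2$.

Let $R\subset[F,F]$ be a normal subgroup of $F$ such that $P=F/R$ is a finite
$p$-group. The Frattini quotient of $P$ is $Q$. We denote by $\Ga_R$ the
bipartite graph with the edge set $P$ and the vertex set
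$P/\langle a\rangle\sqcup P/\langle b\rangle$. It is the quotient of the
Bass--Serre tree of $F$ by $R$. Thus $\pi_1(\Ga_R)=R$, and $\Ga_R$ covers the
complete bipartite graph $K_{p,p}=\Ga_{[F,F]}$. In particular, $\Ga_R$ is a
simple $p$-valent graph of genus
\begin{equation}\label{genusR}
g=1+(1-2/p)\,|P|\,.
\end{equation}

Let $\Omega\subset\Aut(F)$ be generated by the interchange of $a$ and $b$ and
by the maps $(a,b)\mapsto(a^\la,b^\mu)$ with $\la,\mu\in\F_p^\times$. We say
that $R$ is {\it asymmetric} if no non-trivial element of $\Omega$ preserves
it.

\begin{Proposition}\label{pi3}
If $R$ is asymmetric and $g$ is given by (\ref{genusR}), then $H_3(\Delta_g)$
maps onto $(\Z/p)^{p-1}$.
\end{Proposition}

\begin{proof}
Let us check that $P$ is its own normalizer in $\Aut(\Ga_R)$. After
multiplication by an element of $P$, an element $\ga$ of the normalizer
preserves the edge $1$. The stabilizers of the ends of this edge are
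$\langle a\rangle$ and $\langle b\rangle$. Hence conjugation by $\ga$ is
induced by an element of $\Omega$ which preserves $R$. So $\ga$ commutes with
$P$, preserves every edge, and is trivial.

Choose a marking of $\Ga_R$. We take $\La=1$ and $d=0$, and we let both $z$
and $\tau$ be the barycenter of the simplex of $\Ga_R$. This cell is maximal
in $Y^P$ by Lemma \ref{rigid}. The sum (\ref{Theta}) has a single non-zero
term, and $\Theta$ is the identity. Since $p(g+1)/|P|>p-2\ge3$, Theorem
\ref{detection} applies with $k=3$. It remains to use Lemma \ref{T}.
\end{proof}

\begin{Lemma}\label{asym}
There are asymmetric subgroups of arbitrarily large index.
\end{Lemma}

\begin{proof}
The largest elementary abelian $p$-quotient of $[F,F]$ is
$M=H_1(K_{p,p};\F_p)$. As a space of $1$-cycles, $M$ is the ideal generated by
$(a-1)(b-1)$ in $\F_p[Q]$. The group $F$ acts on it by multiplication. The
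group $\Omega$ acts through its action on $Q$, up to a sign for the
interchange.

Since $p-1$ is prime to $p$, the augmentation ideal of
$\F_p[\langle a\rangle]$ has a generator $x$ which is multiplied by $\la$
under $a\mapsto a^\la$. Let $y$ be the corresponding element for $b$. The
monomials
$$
m_{ij}=x^{p-1-i}y^{p-1-j}\,,\qquad 0\le i,j\le p-2\,,
$$
form a basis of $M$. Multiplication by $x$ lowers $i$ by one, and
multiplication by $y$ lowers $j$ by one. Hence the span $J$ of
$$
m_{00}\,,\quad m_{01}\,,\quad m_{10}\,,\quad m_{20}\,,\quad
m_{02}+m_{11}+m_{30}
$$
is an ideal.

An element of $\Omega$ which interchanges the two factors does not preserve
$J$, because $m_{20}\in J$ and $m_{02}\notin J$. The element $(\la,\mu)$
multiplies $m_{ij}$ by $\la^{-i}\mu^{-j}$. If it preserves $J$, then
$\mu^2=\la\mu=\la^3$, and so $\la=\mu=1$. Thus the preimage of $J$ in $[F,F]$
is asymmetric.

To finish the proof we show that, if $R$ is asymmetric, then so is its proper
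subgroup $R_1=[R,R]R^p$. Suppose that $\omega\ne1$ in $\Omega$ preserves
$R_1$. Choose $t\in\omega(R)\setminus R$. The group $\omega(R)/R_1$ is an
elementary abelian normal subgroup of $F/R_1$. Therefore $t$ has order $p$ in
$P=F/R$, and $[[R,t],t]\subset R_1$. In other words, $(t-1)^2$ annihilates
$$
R/R_1=H_1(\Ga_R;\F_p)\subset\F_p[P]\,.
$$
But the kernel of $(t-1)^2$ on $\F_p[P]$ has dimension $2|P|/p$. For $p\ge5$
this is smaller than the genus (\ref{genusR}), a contradiction.
\end{proof}

\noindent
{\bf Remark.} The ideal $J$ itself gives $g=1+(p-2)\,p^{(p-1)^2-4}$. For
instance, $\Delta_g$ is not 3-connected for $g=1+3\cdot5^{12}$.

\section{Cyclic covers of planar graphs}\label{planar}

The graphs of the previous section exist only for special values of $g$. In
order to reach all large $g$ we use cycles of higher dimension.

\begin{Proposition}\label{covers}
Let $p\ge17$ be a prime and let $g=1+p(h-1)+c(p-1)$.
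\begin{enumerate}
\item If $7\le h\le p-4$ and $0\le c\le2p-4$, then $\tH_k(\Delta_g)$ maps onto
$\Z/p$ for some $k\le3h+2c+2p-6$.
\item If $h\ge8$, $0\le c\le h$ and $p>h^2$, then $\tH_k(\Delta_g)$ maps onto
$\Z/p$ for some $k\le3h+2c$.
\end{enumerate}
\end{Proposition}

The proof occupies the rest of this section. Note that the hypotheses of (2)
imply those of (1).

\subsection{A set of labels}
We need a subset $A\subset\F_p$ such that
\begin{equation}\label{A}
|A|=h+1\,,\qquad\{0,1,\dots,5\}\subset A\,,\qquad-1\notin A\,,\qquad
\sum_{a\in A}a=c\,.
\end{equation}
In case (1) we add $h-5$ elements of $\{6,\dots,p-2\}$ to $\{0,\dots,5\}$.
Their sum can be any one of $(h-5)(p-2-h)+1\ge2(p-9)+1\ge p$ consecutive
integers. So the last condition can be met.

In case (2) we take
\begin{equation}\label{A2}
A=\{0,1,\dots,h-1,a_*\}\,,\qquad a_*=c-h(h-1)/2\,.
\end{equation}
Here $h\le-a_*\le p-h$, and (\ref{A}) holds again.

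\subsection{The cycle $z$}
Let $\Sigma$ be an oriented sphere with $h+1$ punctures, labeled by the
elements of $A$, and with $c$ marked points. Let $\widetilde\Sigma\to\Sigma$
be the cover with deck group $P=\Z/p$ which is branched at the marked points,
has monodromy $a$ around the puncture labeled $a$, and has monodromy $-1$
around each marked point. By (\ref{A}) this cover exists and is connected. Its
Euler characteristic is $p(1-h)-c(p-1)=1-g$. We fix an identification
$\pi_1(\widetilde\Sigma)=F_g$.

Let $\La$ be the group of orientation-preserving mapping classes of $\Sigma$
which fix each puncture and preserve the set of marked points. It is
torsion-free, since a M\"obius transformation with three fixed points is
trivial. Each element of $\La$ preserves the monodromy. Hence it has a unique
lift to $\widetilde\Sigma$ which fixes the punctures above the puncture
labeled $0$, and this lift commutes with $P$. By the Birman--Hilden theorem
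\cite{BH}, \cite{MH}, two such lifts can be isotopic, up to deck
transformations, only if they come from the same element of $\La$. We thus
obtain an embedding $P\times\La\subset G$.

A {\it spine} of $\Sigma$ is an embedded graph which is a deformation retract
of $\Sigma$ and has the marked points among its vertices. The unmarked
vertices must have valence at least $3$. We use the ribbon graph decomposition
of Teichm\"uller space \cite[Section 1]{Harer}, stated in terms of spines
rather than the dual arc systems:

\smallskip
{\it The space $\mathcal S$ of isotopy classes of metric spines of total
length $1$ is $\La$-equivariantly homeomorphic to the product of the
Teichm\"uller space of a sphere with $h+1+c$ points and an open $h$-simplex.}
\smallskip

Thus $\mathcal S/\La$ is an oriented manifold of dimension
$$
d=3h+2c-4\,.
$$
It is the union of the images of finitely many open simplices of metrics. On
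the $d$-dimensional simplices the marked points are univalent and all other
vertices are trivalent.

The preimage of a spine in $\widetilde\Sigma$ is a marked graph of genus $g$
with an action of $P$. After rescaling the metric, we get a $\La$-map
$\mathcal S\to Y^P$ which is linear on simplices. A face is missing from
$\mathcal S$ if its edges of length zero contain a cycle or join two marked
points. In both cases the preimage of these edges contains a cycle, so the
face goes to the base point. Therefore the fundamental class of
$\mathcal S/\La$ defines a cycle $z\in C_d(Y^P)_\La$.

\subsection{The cell $\tau$}
Let $\Pi$ be the graph of a prism with $h-1$ lateral faces. We embed it in
$\Sigma$ with one puncture in each face, so that the faces are labeled by $A$.
We arrange that a vertical edge $e_1$ separates the faces $2$ and $3$, and
that another vertical edge $e_2$ separates the faces $4$ and $5$.

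Write $c=c_1+c_2$ with $0\le c_1,c_2\le p-2$. We put $c_1$ marked points in
the face $2$ and join them by pendant edges to distinct interior points of
$e_1$. In the same way we put $c_2$ marked points in the face $4$ and join
them to $e_2$. The result is a spine $\overline\Ga$.

Its preimage $\Ga$ is loopless and satisfies the hypothesis of Lemma
\ref{rigid}. Let $\tau$ be a $d$-cell in the simplex of $P$-invariant metrics
on $\Ga$. We give $\Ga$ a metric from the interior of $\tau$. Then the edges of
$\overline\Ga$ have pairwise different lengths.

\subsection{The sum $\Theta$}
For $\la\in\F_p^\times$ let $n_\la$ be the sum of the coefficients in
(\ref{Theta}) over those $\ga$ which act on $P$ as $\la$. By Lemma \ref{T},
\begin{equation}\label{ThetaS}
\Theta=\sum_{\la\in\F_p^\times}n_\la\la^s\qquad\text{on }\ T_{2s}(P)=\Z/p\,.
\end{equation}
By the definition of $z$, the integer $n_\la$ counts, with signs, the pairs
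consisting of

--- a point of $\mathcal S/\La$;

--- an isometry, taken modulo $P$, from the preimage of this spine to $\Ga$,
which twists the action of $P$ by $\la$.

\noindent
Such an isometry identifies the spine with $\overline\Ga$, and this
identification determines the isometry modulo $P$. So we are counting
embeddings of $\overline\Ga$ in the oriented sphere, with faces labeled
bijectively by $A$, for which the resulting cover is the $\la$-twist of $\Ga$.

The labels are determined by the embedding and the cover. Namely, the label of
a face is the monodromy along the corresponding cycle of $\Pi$ plus the number
of marked points in this face. Since $\Pi$ is 3-connected, Whitney's theorem
\cite{Whitney} shows that it has only two embeddings, the original one and its
mirror image. It remains to choose the side of $e_1$ or $e_2$ on which each
pendant edge lies. In particular, the faces originally labeled by
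$$
A_0=A\setminus\{2,3,4,5\}
$$
never contain marked points. Their labels are all multiplied by
$\mu=\pm\la^{-1}$, where the minus sign corresponds to the mirror image. Hence
we must have
\begin{equation}\label{mu}
\mu A_0\subset A\,.
\end{equation}

\begin{Lemma}\label{count}
We have $n_1=\pm1$. For the set (\ref{A2}) we also have $n_\la=0$ unless
$\la=\pm1$.
\end{Lemma}

\begin{proof}
Let $\la=1$. The mirror image is excluded by (\ref{mu}), because $1\in A_0$
and $-1\notin A$. Suppose that $j_1$ pendant edges are moved across $e_1$ and
$j_2$ pendant edges are moved across $e_2$. Then
$$
\{2-j_1,\ 3+j_1,\ 4-j_2,\ 5+j_2\}=\{2,3,4,5\}\quad\text{in }\F_p\,.
$$
The first two elements have the sum $5$, so they form the set $\{2,3\}$. Hence
$j_1\equiv0$ or $-1$, and the same follows for $j_2$. Since
$0\le j_1,j_2\le p-2$, we get $j_1=j_2=0$. So only the original embedding
contributes.

Now let $A$ be the set (\ref{A2}). We show that (\ref{mu}) forces $\mu=1$.
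Since $1\in A_0$, we have $\mu\in A$. If $2\le\mu\le h-1$, then $\mu(h-1)$ and
$\mu(h-2)$ are different integers between $h$ and $p-1$. They cannot both
represent $a_*$. If $\mu=a_*$, then $6a_*$ and $7a_*$ lie in
$A\setminus\{a_*\}=\{0,\dots,h-1\}$. Their difference $a_*$ is then congruent
to an integer of absolute value less than $h$, which contradicts
$h\le-a_*\le p-h$.
\end{proof}

The functions $\la\mapsto\la^s$, $1\le s\le p-1$, form a basis of the space of
functions $\F_p^\times\to\F_p$. Since $n_1=\pm1$, the sum (\ref{ThetaS}) is
non-zero for some $s\le p-1$. In case (2) this sum equals $n_1+(-1)^sn_{-1}$,
so it is non-zero for $s=1$ or for $s=2$.

Set $k=d+2s$. Then $k\le3h+2c+2p-6<g+1$, and Theorem \ref{detection} gives a
surjection $\tH_k(\Delta_g)\to\Z/p$. In case (2) we have $k\le d+4=3h+2c$.
This proves Proposition \ref{covers}. \qed

\section{Proof of Theorem \ref{main}}\label{proof2}

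The space $\Delta_g$ is simply connected \cite{ACP}. So part (1) follows from
Proposition \ref{twoconn} and the Hurewicz theorem, and moreover
$\pi_3(\Delta_g)=H_3(\Delta_g)$. This group is finite for $g\ge3$ by the
rational vanishing recalled in the Introduction. Part (2) now follows from
Proposition \ref{pi3} and Lemma \ref{asym}.

Let us prove (3). By the prime number theorem, the interval
$[0.8\sqrt g,\ 0.9\sqrt g]$ contains $g^{1/2-o(1)}$ primes. On the other hand,
the nine integers $g-j$ with $-2\le j\le6$ have only $g^{o(1)}$ divisors. So,
for large $g$, we may choose a prime $p$ in this interval such that $p-1$
divides none of them. Then there is an integer $h$ with
$$
7\le h\le p-4\,,\qquad h\equiv g\pmod{p-1}\,.
$$
We define $c$ by the equation
$$
h-1+c=\frac{g-h}{p-1}\,,
$$
which is equivalent to $g=1+p(h-1)+c(p-1)$. For large $g$ the right hand side
lies between $1.2p$ and $1.6p$. Hence $0\le c\le2p-4$, and Proposition
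\ref{covers}(1) gives
$$
\kappa(g)\le2(h-1+c)+h+2p\le6.2\,p\le6\sqrt g\,.
$$

The first statement of (4) follows from Proposition \ref{digits} and Lemma
\ref{few}.

For the second statement, let $x$ be large and let $g=up-c+1$ be one of the
integers counted in Lemma \ref{many}. Put $h=u-c+1$. Then
$g=1+p(h-1)+c(p-1)$, and the hypotheses of Proposition \ref{covers}(2) hold.
Therefore
$$
\kappa(g)\le3h+2c\le3u+3\le6\log x+3\le7\log g\,.
$$
All these integers are at most $2x+1$, and their number is at least a positive
constant times $x$. So they form a set of positive lower density, and the
proof is complete. \qed

\section*{Appendix}

Here we prove the two counting estimates used above. The notation $X\ll X'$
means that $X\le CX'$ for an absolute constant $C$ and all large $x$.

\begin{AppLemma}\label{few}
Let $K=\lfloor3\log x/(\log\log x)^2\rfloor$. Only $o(x)$ positive integers
$m\le x$ can be written, for some prime $p$, as a sum of at most $K$ terms
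$\pm p^a$ with $1\le p^a\le3x$.
\end{AppLemma}

\begin{proof}
Such an integer has the form $m=\sum_{i=0}^{L}c_ip^i$, where $\sum|c_i|\le K$
and $L=\lfloor\log_2(3x)\rfloor$. The number of possible vectors $(c_i)$ is at
most
$$
2^K\binom{L+1+K}{K}=x^{o(1)}\,.
$$
So the primes $p\le x^{2/3}$ account for at most $x^{2/3+o(1)}$ integers.

If $p>x^{2/3}$, then $p^2>3x$ and $m=c_0+c_1p$. Either $m\le K$, or
$1\le c_1\le K$ and $p\le2x/c_1$. By Chebyshev's estimate the number of these
integers is
$$
\ll K\sum_{c_1=1}^{K}\frac{x}{c_1\log x}\ll\frac{xK\log K}{\log x}=o(x)\,.
\qedhere
$$
\end{proof}

The second estimate follows the method of N. Romanoff \cite{Rom}. Put
$\rho(m)=(|m|/\varphi(|m|))^2$, where $\varphi$ is Euler's function. We have
$\rho(mm')\le\rho(m)\rho(m')$ and $\sum_{1\le m\le y}\rho(m)\ll y$. We also
need the following standard upper bound from sieve theory
\cite[Chapter 2]{HR}:

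\smallskip
{\it If $D=aa'(ab'-a'b)\neq0$, then an interval of length $y\ge2$ contains
$O(\rho(D)\,y/\log^2y)$ integers $n$ for which both $an+b$ and $a'n+b'$ are
prime. The implied constant is absolute.}

\begin{AppLemma}\label{many}
Let $U=\lfloor\log x\rfloor$. The number of different integers $up-c+1$, where
$p$ is prime and
$$
U\le u\le2U\,,\qquad0\le c\le U/2\,,\qquad x\le up\le2x\,,
$$
is $\gg x$.
\end{AppLemma}

\begin{proof}
By the prime number theorem there are $\gg U^2\cdot x/(U\log x)\gg x$ triples
$(u,p,c)$. By the Cauchy--Schwarz inequality it suffices to show that there
are $\ll x$ pairs of triples with $up-u'p'=c-c'$.

If $c=c'$, then the two triples coincide, because $p,p'>2U$. Otherwise put
$\delta=\gcd(u,u')$. Then $c-c'=\delta t$ with $1\le|t|\le U/\delta$. For
fixed $u,u',c,c'$ the solutions have the form
$$
p=p_0+\frac{u'}{\delta}\,n\,,\qquad p'=p'_0+\frac{u}{\delta}\,n\,,
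$$
where $n$ lies in an interval of length $x\delta/(uu')$. Here
$|D|=uu'|t|/\delta^2$. So the sieve bound leaves
$$
\ll\rho(u)\rho(u')\rho(t)\,\frac{x\delta}{U^2\log^2x}
$$
pairs of primes. Summation over $t$ contributes a factor $\ll U/\delta$,
summation over $c$ a factor $\ll U$, and summation over $u,u'$ a factor
$\ll U^2$. The total is $\ll xU^2/\log^2x\le x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AbCP} D. Abramovich, L. Caporaso, and S. Payne, The tropicalization
of the moduli space of curves, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015).

\bibitem{ACP} D. Allcock, D. Corey, and S. Payne, Tropical moduli spaces as
symmetric $\Delta$-complexes, Bull. London Math. Soc. {\bf 54} (2022).

\bibitem{Arm} M. A. Armstrong, The fundamental group of the orbit space of a
discontinuous group, Proc. Cambridge Philos. Soc. {\bf 64} (1968).

\bibitem{BH} J. Birman and H. Hilden, On isotopies of homeomorphisms of
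Riemann surfaces, Ann. of Math. {\bf 97} (1973).

\bibitem{Chan} M. Chan, Topology of the tropical moduli spaces $\Delta_{2,n}$,
Beitr. Algebra Geom. {\bf 63} (2022).

\bibitem{CGP1} M. Chan, S. Galatius, and S. Payne, Tropical curves, graph
complexes, and top weight cohomology of $\mathcal M_g$, J. Amer. Math. Soc.
{\bf 34} (2021).

\bibitem{CGP2} M. Chan, S. Galatius, and S. Payne, Topology of moduli spaces
of tropical curves with marked points, in: Facets of Algebraic Geometry,
Vol.~I, Cambridge Univ. Press, 2022.

\bibitem{CV} M. Culler and K. Vogtmann, Moduli of graphs and automorphisms of
free groups, Invent. Math. {\bf 84} (1986).

\bibitem{tD} T. tom Dieck, Transformation Groups, de Gruyter, 1987.

\bibitem{GMV} H. Glover, G. Mislin, and S. Voon, The $p$-primary Farrell
cohomology of $\Out(F_{p-1})$, in: Geometry and Cohomology in Group Theory,
Cambridge Univ. Press, 1998.

\bibitem{HR} H. Halberstam and H.-E. Richert, Sieve Methods, Academic Press,
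1974.

\bibitem{Harer} J. Harer, The virtual cohomological dimension of the mapping
class group of an orientable surface, Invent. Math. {\bf 84} (1986).

\bibitem{Kon} M. Kontsevich, Formal (non)commutative symplectic geometry, in:
The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.

\bibitem{MH} C. Maclachlan and W. Harvey, On mapping-class groups and
Teichm\"uller spaces, Proc. London Math. Soc. {\bf 30} (1975).

\bibitem{Rom} N. P. Romanoff, \"Uber einige S\"atze der additiven
Zahlentheorie, Math. Ann. {\bf 109} (1934).

\bibitem{Whitney} H. Whitney, Congruent graphs and the connectivity of graphs,
Amer. J. Math. {\bf 54} (1932).

\bibitem{W} T. Willwacher, M. Kontsevich's graph complex and the
Grothendieck--Teichm\"uller Lie algebra, Invent. Math. {\bf 200} (2015).

\end{thebibliography}

\end{document}
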